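\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\makeatletter
\renewcommand{\subsubsection}{\@startsection{subsubsection}{3}{0mm}{1.5ex}{-0.5em}{\normalfont\itshape}}
\makeatother
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{ddd}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}

\title{Eta invariants, corners, and hyperbolic manifolds\\
which do not bound geometrically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent MSC: 58J28 (primary), 57R20, 22E40 (secondary)

\begin{abstract}
\begin{enumerate}
\item In every dimension $4k-1$ we construct closed oriented hyperbolic
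manifolds whose eta invariant is not an integer. They are not totally geodesic
boundaries of oriented hyperbolic manifolds of finite volume. Closed examples
were known in dimension three.
\item In each of these dimensions the eta invariants of closed hyperbolic
manifolds are dense modulo $\Z$.
\item The Pontryagin numbers with values in Deligne cohomology give further,
independent obstructions. In dimensions $4k-1\ge7$ there are manifolds with
integral eta invariant which do not bound geometrically.
\item All examples are assembled from copies of a hyperbolic manifold with
corners. Their secondary invariants are sums over the corners of highest
codimension, and we control these sums through the identifications of the faces.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Geometric boundaries and the eta invariant}

\subsubsection{}
A closed oriented hyperbolic manifold $M$ \emph{bounds geometrically} if it is
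the totally geodesic boundary of a compact oriented hyperbolic manifold.
Questions of this kind go back to Farrell and Zdravkovska \cite{FZ}. Manifolds
which bound geometrically exist in all dimensions \cite{LR2}, and many
arithmetic manifolds are totally geodesic hypersurfaces of hyperbolic manifolds
\cite{KRS}.

\subsubsection{}
Assume that $\dim M=4k-1$, and let $\eta(M)$ be the eta invariant of the
signature operator \cite{APS}. Long and Reid \cite{LR1} observed that $\eta(M)$
is an integer if $M$ bounds geometrically. For $k=1$ the eta invariants of
closed hyperbolic manifolds are dense in $\R$ by work of Meyerhoff and Neumann
\cite{MN}. Hence many hyperbolic three-manifolds do not bound geometrically.

\subsubsection{}
This leaves the following problem. \emph{For $k\ge2$, is there a closed oriented
hyperbolic $(4k-1)$-manifold with non-integral eta invariant? Is there one which
does not bound geometrically?}

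The density theorem in dimension three rests on hyperbolic Dehn surgery, which
is not available in higher dimensions. To our knowledge no example was known for
any $k\ge2$. The closest result is due to Chen \cite{Ch}. In all dimensions
$n\ge4$ with $n\not\equiv3\pmod4$ he finds closed hyperbolic manifolds which do
not bound any compact manifold. The dimensions $4k-1$ are the ones omitted
there. In dimension seven a topological argument of that kind cannot succeed,
because every closed oriented seven-manifold is an oriented boundary.

\subsection{The results}

\subsubsection{}
We answer both questions for all $k$. Let $B_{2k}$ be the Bernoulli number.

\begin{theorem}\label{main}
Let $k\ge1$, and let $p>4^k$ be a prime which does not divide the numerator of
$B_{2k}$. There are closed connected oriented hyperbolic $(4k-1)$-manifolds
$M_0,\dots,M_{p-1}$ of equal volume with
$$\eta(M_l)\equiv l/p\pmod\Z\ .$$
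For $l\neq0$ the manifold $M_l$ is not the totally geodesic boundary of any
oriented complete hyperbolic manifold of finite volume.
\end{theorem}

Letting $p$ grow, we see that the eta invariants of closed hyperbolic
$(4k-1)$-manifolds are dense in $\R/\Z$.

\subsubsection{}
One may also ask whether the obstruction of Long and Reid is the only one.

\begin{theorem}\label{second}
For every $k\ge2$ there is a closed connected oriented hyperbolic
$(4k-1)$-manifold with integral eta invariant which is not the totally geodesic
boundary of any oriented complete hyperbolic manifold of finite volume.
\end{theorem}

\subsubsection{}
Both theorems follow from a statement about Deligne cohomology. Let $\cP$ be the
group of integral polynomials of cohomological degree $4k$ in the Pontryagin
classes. Using Pontryagin roots we view $P\in\cP$ as a symmetric polynomial
$P(x_0,\dots,x_{2k-1})$, homogeneous of degree $k$ in the $x_j^2$. For a
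partition $\mu=(\mu_1,\mu_2,\dots)$ of $k$ let $P[\mu]$ be the coefficient of
$x_1^{2\mu_1}x_2^{2\mu_2}\cdots$. The functionals $P\mapsto P[\mu]$ form a basis
of $\mathrm{Hom}(\cP,\Z)$.

For a closed oriented Riemannian $(4k-1)$-manifold $M$, the Levi-Civita
connection lifts $P$ to a class in $H^{4k}_{Del}(M)$. Its value on the
fundamental cycle is a number $\hat P(M)\in\R/\Z$. Let $L_k$ be the Hirzebruch
polynomial. Its coefficients are $p$-integral for $p>2k+1$.

\begin{theorem}\label{general}
Let $p>4^k$ be a prime. Let $\varphi:\cP\to\F_p$ be one of the following maps:
\begin{enumerate}
\item $\varphi(P)=P[\mu]$ for a partition $\mu$ of $k$,
\item $\varphi(P)=xP[k]+yP[k-1,1]$ with $x,y\in\F_p$, if $k\ge2$.
\end{enumerate}
Then there are closed connected oriented hyperbolic $(4k-1)$-manifolds $M_l$,
$l\in\F_p$, of equal volume such that in $\R/\Z$
$$\hat P(M_l)=\frac{l\,\varphi(P)}{p}\quad\text{for all }P\in\cP\ ,\qquad
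\eta(M_l)=\frac{l\,\varphi(L_k)}{p}\ .$$
\end{theorem}

In particular, no nonzero $P\in\cP$ has $\hat P=0$ on all closed oriented
hyperbolic $(4k-1)$-manifolds.

\subsection{Corners and secondary invariants}

\subsubsection{}
Our construction has a parallel in Bunke's index theory for manifolds with corners
\cite{Bu}. There one fixes an admissible decomposition of the boundary into
faces and closes off the faces by additional data, called tamings, which must
agree at the corners. When the local index forms drop out, the eta terms produce
a class in Deligne cohomology which records the closing data.

The analytic tamings of \cite{Bu} would not give hyperbolic manifolds. We
close each face by pairing it with an oppositely
oriented copy. The condition at the corners is a system of dihedral
relations. As a result we need only the classical index theorem, and none of the
analysis of \cite{Bu}.

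\subsubsection{}
Suppose that we cut $M$ along a totally geodesic hypersurface $H$ and reglue by
an isometry $g$ of order $p$. Modulo $\Z$ the eta invariant changes by that of
the mapping torus of $g$. This was used in dimension three by Meyerhoff and
Ruberman \cite{MR}, who produced rational jumps of the eta invariant in this
way. The change is a sum over the fixed points of $g$.

In higher dimensions the difficulty is to find $(H,g)$ for which this sum is
nonzero. One must know all the fixed points, and their contributions tend to
cancel. For example, they cancel for the diagonal action on a product of
$2k-1\ge3$ surfaces.

\subsubsection{}
We construct a hyperbolic manifold whose corners look like those of a product of
$2k-1$ polygons with angles $\pi/p$. We then close the faces in such a way that
each polygon factor is coupled to the next one. The fixed points of $g$ are
corners, and the coupling makes a prescribed monomial survive in the fixed point
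sum.

\section{Further remarks}

\subsection{Conventions and quoted results}

\subsubsection{}
Throughout, $k\ge1$, $r:=2k-1$, $n:=2r+1=4k-1$, and $p>4^k$ is a prime. We will
use the inequalities
$$p\ge5\ ,\qquad p>n+1\ ,\qquad p-1>2r\ ,\qquad p>2^r\ .$$
Manifolds are connected only if we say so.

\subsubsection{}\label{facts}
We use the following standard results.
\begin{enumerate}
\item \cite{ChS} A metric connection $\nabla$ on a real vector bundle $E$
determines a homomorphism $\hat P(\nabla)$ from smooth $n$-cycles to $\R/\Z$
with $\hat P(\nabla)(\partial c)=\int_cP(\nabla)$. It is natural, and it is
unchanged by adding a trivial connection. If $\nabla$ is flat, it is a class in
$H^n(\,\cdot\,;\R/\Z)$ with Bockstein $\pm P(E)$.
\item \cite{APS} If $W^{4k}$ is compact, oriented, and a Riemannian product near
the boundary, then $\eta(\partial W)=\int_WL_k-\mathrm{sign}(W)$.
\item \cite{CS,ChS,APS} The Pontryagin forms and the numbers $\hat P(M)$ and
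$\eta(M)$ are conformal invariants.
\item \cite{Hi,Wa} There is an integer $D$ whose prime factors are at most
$2k+1$ with $DL_k\in\cP$. Two copies of any closed oriented $n$-manifold form an
oriented boundary.
\end{enumerate}
By 1., 2. and 4. every closed oriented Riemannian $n$-manifold satisfies
\begin{equation}\label{etaP}
2D\,\eta(M)=2\,\widehat{DL_k}(M)\quad\text{in }\R/\Z\ .
\end{equation}

\subsection{About the contents}

\subsubsection{}
Section \ref{sec3} reduces the problem to a fixed point sum. Its ingredients are
classical. The argument for geometric boundaries is that of \cite{LR1}, the
regluing follows \cite{MR}, and the invariants of lens spaces go back to Millson
\cite{Mi}.

\subsubsection{}
Section \ref{sec4} constructs the manifold with corners. It is a dihedral
variant of the right-angled block of Charney and Davis \cite{CD}. The use of
congruence subgroups and spinor norms to control intersections is due to Millson
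and Raghunathan \cite{MiR}. Right-angled blocks have also been applied by
Bustamante, Reyes and Riolo to flat manifolds, in order to obtain hyperbolic
manifolds with nontrivial characteristic classes.

\subsubsection{}
In Section \ref{sec5} we close the faces with the reflection group construction
\cite{Da}. The homomorphism used there is modelled on the characteristic
functions of \cite{DJ}. In Section \ref{sec6} we choose this homomorphism and
prove the theorems. The dihedral block and the choice of the corner data are the
new parts of the argument.

\section{Secondary invariants of mutations}\label{sec3}

\subsection{Geometric boundaries}

\subsubsection{}\label{collar}
Near a two-sided closed totally geodesic hypersurface $H$ a hyperbolic metric
has the form $dt^2+\cosh^2(t)\,ds_H^2$. On a cusp with flat cross section $F$ it
has the form $dt^2+e^{-2t}ds_F^2$. Both metrics are conformal to products, by a
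factor which depends only on $t$.

\begin{lem}\label{obstr}
Let $M$ be a closed oriented hyperbolic $n$-manifold. If $\hat P(M)$ has order
$p$ for some $P\in\cP$, then $M$ is not the totally geodesic boundary of an
oriented complete hyperbolic manifold of finite volume.
\end{lem}
\begin{proof}
Suppose that it is. Truncate the cusps along flat cross sections $F_i$, and
change the metric conformally so that it is a product near the boundary. The
resulting metric is conformally flat, so its Pontryagin forms vanish. Hence
$\hat P(M)+\sum_i\hat P(F_i)=0$.

The invariant $\hat P$ vanishes on flat tori. Therefore $\hat P(F_i)$ is
annihilated by the order of the holonomy group of $F_i$. This group is a finite
subgroup of $GL(n,\Z)$, so the prime factors of its order are at most $n+1<p$.
This is a contradiction.
\end{proof}

\subsection{Doubles and mutations}

\subsubsection{}
Let $H$ be a closed connected two-sided totally geodesic hypersurface in a
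closed connected oriented hyperbolic $n$-manifold $M$. Let $g$ be an orientation
preserving isometry of $H$. Cutting along $H$ and regluing by $g$ gives the
\emph{mutation} $M^g$. It is a closed connected oriented hyperbolic manifold of
the same volume. Let $T_g$ be the mapping torus of $g$ with a local product
metric.

\begin{lem}\label{mut}
Let $\iota$ be one of the $\R/\Z$-valued invariants $\hat P$ or $\eta$.
\begin{enumerate}
\item We have $\iota(M^g)-\iota(M)=\pm\iota(T_g)$, where the sign is fixed by
the orientation conventions.
\item If $M$ is the double of a compact oriented hyperbolic manifold with
totally geodesic boundary, then $\iota(M)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that a Riemannian $4k$-manifold $W$ is locally the product of a manifold
of dimension less than $4k$ with an interval or a surface. Its Pontryagin forms
are then locally pulled back from the first factor, so they vanish in degree
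$4k$. If $W$ is compact, oriented and a product near the boundary, it follows
that $\iota(\partial W)=0$. We construct such a $W$ in both cases.

1. By \ref{collar} we may assume that the metric is a product on a collar
$H\times[-\epsilon,\epsilon]$. Let $S$ be the rectangle
$[-\epsilon,\epsilon]\times[0,1]$ with an open disc removed from its interior.
Choose a metric on $S$ which is the standard one near the four sides and a
product near the new boundary circle. Cut $H\times S$ along an arc from this
circle to the upper side, and reglue by $g$. Attach the resulting $H$-bundle
along the two vertical sides to
$$\big(M\setminus H\times(-\epsilon,\epsilon)\big)\times[0,1]\ .$$
The boundary of the manifold so obtained consists of $M^g$, $-M$ and $\mp T_g$.

2. After a conformal change, $M$ consists of two copies of a manifold $M'$ with
product collar, joined by a cylinder $\partial M'\times[-\epsilon,\epsilon]$.
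Let $S'$ be a disc with two right-angled corners and sides of lengths $1$ and
$2\epsilon$, with a product metric near each side. Attach $\partial M'\times S'$
to $M'\times[0,1]$ along the side of length $1$. The result has boundary $M$.
\end{proof}

\subsection{The fixed point sum}

\subsubsection{}
Assume now that $g^p=1$ and that the fixed points of $g$ are isolated. At a
fixed point $x$ choose an orientation preserving identification
$T_xH\cong\C^r$ in which $g$ acts diagonally by $e^{2\pi i\theta_j(x)/p}$. We
call $\theta_j(x)\in\F_p^\times$ the rotation numbers, and we set
\begin{equation}\label{phig}
\varphi_g(P):=\sum_{g(x)=x}
\frac{P(1,\theta_1(x),\dots,\theta_r(x))}{\theta_1(x)\cdots\theta_r(x)}\in\F_p\ .
\end{equation}

\begin{lem}\label{loc}
We have $\hat P(T_g)=\pm\varphi_g(P)/p$, with a sign independent of $P$.
\end{lem}
\begin{proof}
Let the generator of $\Z/p$ act on $H\times D^2$ by $(g,e^{2\pi i/p})$. The
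quotient of the boundary is $\pm T_g$. The fixed points are the points $(x,0)$,
with rotation numbers $\theta_1,\dots,\theta_r$ and $\theta_0:=1$.

Start with a product metric which is cylindrical near the boundary. The form $P$
vanishes for this metric. Deform it equivariantly in the interior so that it
becomes Euclidean near the fixed points. The integral of $P$ remains zero.
Remove small balls around the fixed points and divide by $\Z/p$. By
\ref{facts}, 1., the number $\pm\hat P(T_g)$ is the sum of the values of
$\hat P$ on the lens spaces $L(\theta)=S^n/(\Z/p)$, computed for the flat
bundles given by the tangent representations.

Such a bundle is pulled back from $B\Z/p$. There its class $P$ equals
$P(\theta_0,\dots,\theta_r)\,y^{2k}$, where $y$ is the standard generator of
$H^2(B\Z/p;\Z)$. The Bockstein identifies $H^n(B\Z/p;\R/\Z)$ with
$H^{4k}(B\Z/p;\Z)$, and the preimage of $y^{2k}$ has the value $\pm1/p$ on
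$L(1,\dots,1)$. Finally, raising the coordinates to suitable powers shows that
$$[L(\theta)]=(\theta_0\cdots\theta_r)^{-1}\,[L(1,\dots,1)]
\quad\text{in }H_n(B\Z/p;\Z)\ .\qedhere$$
\end{proof}

\begin{prop}\label{reduce}
In this situation there are closed connected oriented hyperbolic $n$-manifolds
$M_l$, $l\in\F_p$, of equal volume such that $\hat P(M_l)=l\varphi_g(P)/p$ for
all $P\in\cP$ and $\eta(M_l)=l\varphi_g(L_k)/p$ in $\R/\Z$.
\end{prop}
\begin{proof}
Cut $M$ along $H$, and let $M_0$ be the double of one component. It contains a
copy of $H$. Let $M_l$ be the mutation of $M_0$ along this copy by $g^l$. Then
$M_{l+1}=M_l^g$, so Lemma \ref{mut} gives $\iota(M_l)=\pm l\,\iota(T_g)$.

The formula for $\hat P$ follows from Lemma \ref{loc}, after replacing $l$ by
$-l$ if necessary. Since $M_p=M_0$, we also have $p\,\eta(M_l)\in\Z$. As $p$
does not divide $2D$, equation (\ref{etaP}) now determines $\eta(M_l)$ modulo
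$\Z$.
\end{proof}

\section{A hyperbolic manifold with corners}\label{sec4}

\subsection{The lattice}

\subsubsection{}
Let $K:=\Q(\cos(2\pi/p))\subset\R$, with ring of integers $\cO$. This field is
totally real and different from $\Q$. Put $\xi:=e^{i\pi(p-1)/p}$, which is a
primitive $p$-th root of unity. On the $\cO$-module $\Z[\xi]$ we consider the
form $b(z,z'):=z\bar z'+\bar zz'$. It is positive definite at every embedding of
$K$. Any two distinct powers of $\xi$ form an $\cO$-basis of $\Z[\xi]$.

\subsubsection{}\label{wedge}
The $p$ lines in $\C$ perpendicular to the $\xi^i$, $i\in\Z/p$, divide the plane
into $2p$ sectors of angle $\pi/p$. The pairs of inward normals of these sectors
are $(\xi^i,\xi^{i+1})$ and $(-\xi^i,-\xi^{i+1})$. Each of these pairs is a
positively oriented basis of $\C$.

\subsubsection{}
Choose $\delta\in\cO$ which is positive, and all of whose other conjugates are
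negative. We form the orthogonal sum
$$\Lambda:=\Z[\xi]^r\oplus\cO w\oplus\cO t\ ,\qquad b(w,w):=2\ ,\quad
b(t,t):=-\delta\ .$$
The form $b$ has signature $(n,1)$, and its other conjugates are positive
definite. In particular it is anisotropic over $K$. Let $\HH^n$ be one sheet of
the hyperboloid $b(x,x)=-1$. By \cite{BHC} the group $SO(\Lambda)$ is a
cocompact lattice in $SO(n,1)$, and hence finitely generated.

Let $v_{j,i}$ be the vector $\xi^i$ in the $j$-th summand, and put
$$R:=\{v_{j,i}\mid 1\le j\le r,\ i\in\Z/p\}\cup\{w\}\ .$$
We write $z_1,\dots,z_n$ for the vectors $v_{j,0}$, $v_{j,1}$ and $w$. Together
with $t$ they form an $\cO$-basis of $\Lambda$.

\begin{lem}\label{level}
There is an integer $N_1\ge5$ such that the group of all
$\gamma\in SO(\Lambda)$ with $\gamma\equiv1\pmod{N_1}$ is torsion-free and
preserves $\HH^n$.
\end{lem}
\begin{proof}
The group is torsion-free for $N_1\ge3$ by Minkowski's lemma. The spinor norm
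$SO(\Lambda)\to K^\times/(K^\times)^2$ has finite image, since its domain is
finitely generated. For each nontrivial class in the image choose an odd prime
$\mathfrak q$ of $K$ such that the class is not a square in $K_{\mathfrak q}$.
Let $N_1$ be divisible by all these primes.

An element $\gamma\equiv1\pmod{\mathfrak q}$ lies in a pro-$\ell$ subgroup of
$SO(\Lambda\otimes K_{\mathfrak q})$ with $\ell$ odd. It is a square in that
group, so its local spinor norm is trivial. Hence every
$\gamma\equiv1\pmod{N_1}$ has trivial spinor norm. If we write such a $\gamma$
as a product of reflections, the number of reflections in vectors of negative
length is therefore even. Only these reflections exchange the two sheets.
\end{proof}

\subsubsection{}
Let $\Lambda^\#$ be the dual lattice. Choose an integer $N_0\ge1$ with
$N_0\Lambda^\#\subseteq\Lambda$, and put $N:=N_0N_1$.

\begin{lem}\label{integral}
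If $\gamma\in SO(\Lambda\otimes K)$ satisfies $\gamma z_i\in z_i+N\Lambda$ for
$i=1,\dots,n$, then $\gamma\in SO(\Lambda)$ and $\gamma\equiv1\pmod{N_1}$.
\end{lem}
\begin{proof}
We take determinants with respect to the basis $z_1,\dots,z_n,t$. Then
$b(t,y)=-\delta\det(z_1,\dots,z_n,y)$. Since $\det\gamma=1$, for $y\in\Lambda$
we get
$$b(\gamma t,y)=-\delta\det(\gamma z_1,\dots,\gamma z_n,y)\equiv b(t,y)
\pmod N\ .$$
Thus $\gamma t-t\in N\Lambda^\#\subseteq N_1\Lambda$.
\end{proof}

The elements described in Lemma \ref{integral} form a subgroup $\Gamma$ of
finite index in $SO(\Lambda)$. By Lemma \ref{level} the quotient
$Q:=\Gamma\backslash\HH^n$ is a closed orientable hyperbolic manifold.

\subsection{The hypersurfaces}

\subsubsection{}
For $v\in R$ we define
$$R_v:=\{u\in\Lambda\mid b(u,u)=2,\ u\equiv v\bmod N\Lambda\}\ .$$
This set is $\Gamma$-invariant. The hyperplanes $u^\perp\subset\HH^n$,
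$u\in R_v$, form a locally finite family. Indeed, if $u^\perp$ meets a given
compact set, then $u$ is bounded at every embedding of $K$. Let $Y_v\subset Q$
be the image of the union of these hyperplanes. We write
$Y_{j,i}:=Y_{v_{j,i}}$ and $Y:=Y_w$.

\begin{prop}\label{arr}
\begin{enumerate}
\item Each $Y_v$ is a closed embedded cooriented totally geodesic hypersurface.
\item Let $x\in Q$ and $R(x):=\{v\in R\mid x\in Y_v\}$. The normal vectors at
$x$, scaled to length $\sqrt2$, have the same inner products as the
corresponding elements of $R(x)$. For each $j$ the set $R(x)$ contains none,
one, or all of the $v_{j,i}$.
\item The intersection of all $Y_v$, $v\in R$, is a single point.
\end{enumerate}
\end{prop}
\begin{proof}
Let $u\in R_v$ and $u'\in R_{v'}$ be such that $u^\perp$ and $u'^\perp$ meet in
$\HH^n$. Then $u$ and $u'$ lie in a positive definite subspace at every
embedding of $K$. By the Cauchy--Schwarz inequality, all conjugates of
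$$b(u,u')-b(v,v')\in N\cO$$
have absolute value at most $4$. Since $N\ge5$, this element is zero. If $v=v'$,
we get $b(u-u',u-u')=0$ and hence $u=u'$. This proves 1. and the first part
of 2.

Suppose that $v$ and $v'$ are distinct and belong to the $j$-th summand. Every
$v_{j,i}$ can be written as $\alpha v+\beta v'$ with $\alpha,\beta\in\cO$. Then
$\alpha u+\beta u'$ belongs to $R_{v_{j,i}}$, and its hyperplane contains
$u^\perp\cap u'^\perp$. This completes the proof of 2.

The point $x_0\in\HH^n\cap\R t$ lies on all hyperplanes $v^\perp$, $v\in R$. Let
$x\in\HH^n$ be any point whose image lies in all $Y_v$. Choose
$u_i\in R_{z_i}$ with $x\in u_i^\perp$. The $u_i$ have the same Gram matrix as
the $z_i$. By Witt's theorem there is an isometry $\gamma$ of $\Lambda\otimes K$
with $\gamma z_i=u_i$. Composing with the reflection in $t$ if necessary, we can
arrange that $\det\gamma=1$. Then $\gamma\in\Gamma$. Both $\gamma x_0$ and $x$
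lie in $\HH^n\cap\bigcap_iu_i^\perp$, so they are equal.
\end{proof}

\subsubsection{}
The tangent space of $Y$ at the point of Proposition \ref{arr}, 3., is
identified with $\C^r$. We orient $Q$, and thereby the cooriented hypersurface
$Y$, so that this identification preserves the orientation.

\subsection{Faces and vertices}

\subsubsection{}\label{faces}
Let $X$ be obtained by cutting $Q$ along all $Y_{j,i}$. We do not cut along $Y$.
By Proposition \ref{arr} and \ref{wedge}, $X$ is a compact oriented hyperbolic
manifold with corners. Its tangent cones are orthogonal products of a linear
space, half lines, and plane sectors of angle $\pi/p$.

Let $F_{j,i}$ be the union of the boundary hypersurfaces of $X$ which come from
the two sides of $Y_{j,i}$. For fixed $j$, a point of $X$ lies in no face
$F_{j,i}$, in one of them, or in exactly two faces $F_{j,i}$ and $F_{j,i+1}$.
In the last case the two faces meet at the angle $\pi/p$. Faces with different
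$j$ meet orthogonally.

\subsubsection{}\label{vertices}
The preimage $X_Y\subset X$ of $Y$ is a cooriented totally geodesic hypersurface
orthogonal to all faces. A \emph{vertex of type}
$(i_1,\dots,i_r)\in(\Z/p)^r$ is a point of $X_Y$ which lies in
$F_{j,i_j}\cap F_{j,i_j+1}$ for every $j$.

All vertices lie over the point of Proposition \ref{arr}, 3. By \ref{wedge}
there are exactly $2^r$ vertices of each type. Let $\mathbf n_{j,i}$ be the
inward normal of $F_{j,i}$. At every vertex the sequence
\begin{equation}\label{posit}
(\mathbf n_{1,i_1},\mathbf n_{1,i_1+1},\dots,\mathbf n_{r,i_r},\mathbf n_{r,i_r+1})
\end{equation}
is a positively oriented basis of the tangent space of $X_Y$.

\begin{lem}\label{nu}
There is a component $V$ of $X_Y$ which contains the same number $\nu$ of
vertices of each type, where $1\le\nu\le2^r$.
\end{lem}
\begin{proof}
Fix $j$, an element $i\in\Z/p$, and indices $i_l$ for $l\ne j$. Intersect $X_Y$
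with $F_{j,i}$ and with all $F_{l,i_l}\cap F_{l,i_l+1}$, $l\neq j$. This gives a
compact one-manifold. Its boundary points are the vertices with the given $i_l$
and with $i_j=i$ or $i_j=i-1$.

Orient it by the tangent vector $\tau$ for which (\ref{posit}) is positive when
the $j$-th pair is replaced by $(\mathbf n_{j,i},\tau)$. By the positivity of
(\ref{posit}), $\tau$ points inward at the vertices with $i_j=i$ and outward at
those with $i_j=i-1$. Hence each component of $X_Y$ contains equally many
vertices of these two types. Varying $j$ and the indices, we see that it
contains equally many vertices of all types. Let $V$ be any component which
contains a vertex.
\end{proof}

Since $p>2^r$, the number $\nu$ is invertible in $\F_p$.

\section{Closing the faces}\label{sec5}

\subsection{The polygon group}

\subsubsection{}
Consider the regular hyperbolic $p$-gon with angles $\pi/p$, and number its
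sides counterclockwise by $\Z/p$. The reflections in the sides generate the
group
$$G=\langle s_i,\ i\in\Z/p\mid s_i^2=(s_is_{i+1})^p=1\rangle\ .$$
At the vertex between the sides $i$ and $i+1$ the inward normals, in this order,
are positively oriented. Let $G^+$ be the orientation preserving subgroup. The
orbifold $G^+\backslash\HH^2$ is a sphere with $p$ cone points of order $p$.

\subsubsection{}\label{Delta}
Given a sphere with $h\ge5$ cone points of order $p$, take the cyclic $p$-fold
covering branched over two of them. This is an orbifold covering by a sphere
with $p(h-2)$ cone points of order $p$. By iteration we find arbitrarily large
multiples $h$ of $p$ for which $G^+$ has a subgroup of finite index
$$\Delta=\langle y_1,\dots,y_h\mid y_a^p=y_1\cdots y_h=1\rangle\ .$$
Here $y_a$ is the counterclockwise rotation by $2\pi/p$ about a lift of the
$a$-th cone point. Every nontrivial finite subgroup of $\Delta$ is conjugate to
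one of the groups $\langle y_a\rangle$. We call such numbers $h$
\emph{admissible}.

\subsection{Corner data}

\begin{ddd}
A corner datum consists of an admissible number $h$ and of elements
$c_{j,a},d_{j,a}\in\F_p^\times$ for $1\le j\le r$ and $1\le a\le h$, such that
$\sum_ac_{j,a}=\sum_ad_{j,a}=0$ for every $j$.
\end{ddd}

\subsubsection{}
Let $A:=\F_p^r$ with basis $e_1,\dots,e_r$, and put $e_{r+1}:=0$. A corner datum
determines homomorphisms
$$\lambda_j:\Delta\to A\ ,\qquad\lambda_j(y_a):=c_{j,a}e_j-d_{j,a}e_{j+1}\ .$$
Their sum is a homomorphism $\lambda:\Delta^r\to A$. Let $\Pi:=\ker\lambda$.

For every $\mathbf a=(a_1,\dots,a_r)\in\{1,\dots,h\}^r$ the vectors
$\lambda_j(y_{a_j})$ form a basis of $A$, because their matrix is triangular
with nonzero diagonal. Thus $\lambda$ is surjective and injective on finite
subgroups. In particular $\Pi$ is torsion-free. Solving the triangular system
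gives
\begin{equation}\label{theta}
e_1=\sum_{j=1}^r\theta_j(\mathbf a)\,\lambda_j(y_{a_j})\ ,\qquad
\theta_j(\mathbf a):=
\frac{d_{1,a_1}\cdots d_{j-1,a_{j-1}}}{c_{1,a_1}\cdots c_{j,a_j}}\neq0\ .
\end{equation}

\begin{prop}\label{fixed}
For every corner datum there exist
\begin{enumerate}
\item a closed connected oriented hyperbolic $n$-manifold $M$,
\item a closed connected two-sided totally geodesic hypersurface $H\subset M$,
\item an orientation preserving isometry $g$ of $H$ with $g^p=1$,
\end{enumerate}
such that the fixed set of $g$ consists of $\nu$ points for each
$\mathbf a\in\{1,\dots,h\}^r$. Their rotation numbers are
$\theta_1(\mathbf a),\dots,\theta_r(\mathbf a)$.
\end{prop}
\begin{proof}
For $x\in X$ let $G_{x,j}\subset G$ be generated by the $s_i$ with
$x\in F_{j,i}$, and put $G_x:=\prod_jG_{x,j}\subset G^r$. We define
$$U:=(G^r\times X)/\!\sim\ ,\qquad
(u,x)\sim(u',x)\iff u^{-1}u'\in G_x\ .$$
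By \ref{faces} the group $G_x$ is the finite reflection group whose chamber is
the tangent cone of $X$ at $x$. Hence $U$ is a hyperbolic manifold without
boundary. We orient $\{u\}\times X$ by multiplying the orientation of $X$ with
the product of the signs of $u_1,\dots,u_r$. This orients $U$.

The group $G^r$ acts properly and cocompactly on $U$ by isometries. The
stabilizer of $[u,x]$ is $uG_xu^{-1}$. The subgroup $\Delta^r$ preserves the
orientation, and $\Pi$ acts freely. Thus $\Pi\backslash U$ is a closed oriented
hyperbolic manifold, on which $A=\Delta^r/\Pi$ acts.

Let $V$ be as in Lemma \ref{nu}, and let $H$ be the image of $G^r\times V$ in
$\Pi\backslash U$. Since $V$ is cooriented and orthogonal to the faces, $H$ is a
closed embedded cooriented totally geodesic hypersurface. It is connected,
because $V$ is connected and meets every face. The group $A$ preserves $H$ and
its orientation. Let $M$ be the component of $\Pi\backslash U$ containing $H$,
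and let $g$ be the action of $e_1$ on $H$.

It remains to find the fixed points. The stabilizer in $A$ of the image of
$[u,x]$ is
$$\sum_{j=1}^r\lambda_j\big(\Delta\cap u_jG_{x,j}u_j^{-1}\big)\ .$$
Each of these intersections is trivial or conjugate in $\Delta$ to some
$\langle y_{a_j}\rangle$. The second case requires $G_{x,j}$ to be dihedral of
order $2p$. All coefficients in (\ref{theta}) are nonzero. Therefore the
stabilizer contains $e_1$ if and only if the second case occurs for every $j$.
In particular $x$ must be a vertex.

By Lemma \ref{nu}, the points $[u,x]$ with $x$ a vertex of $V$ form $\nu$ copies
of the $G^r$-set of $r$-tuples of vertices of the polygon tiling of $\HH^2$.
Hence the points just found form $\nu$ orbits of $\Delta^r$ for each tuple
$\mathbf a$ of cone points. The stabilizer of such a point maps onto $A$. Each
of these orbits is therefore a single $\Pi$-orbit, and it gives one fixed point
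in $H$.

To compute the rotation numbers, multiply $u$ on the right by an element of
$G_x$ so that all $u_j$ lie in $G^+$. Then $u$ maps the oriented space $T_xV$ to
the oriented tangent space of $H$. By (\ref{posit}), $T_xV$ is the oriented sum
of $r$ planes, and $G_{x,j}$ acts on the $j$-th plane as it does on the tangent
plane at the corresponding vertex of the polygon. Thus $\lambda_j(y_{a_j})$
rotates the $j$-th plane by $2\pi/p$ and fixes the others. The assertion now
follows from (\ref{theta}).
\end{proof}

\section{The choice of the corner data}\label{sec6}

\subsection{Power sums}

\begin{lem}\label{moments}
Let $\sigma_1,\dots,\sigma_r:\Z^2\to\F_p$ be functions supported in
$\{1,\dots,r\}\times\{0,\dots,r\}$. There is a corner datum such that
$$\sum_{a=1}^hc_{j,a}^{-\alpha}\,d_{j,a}^{\,\beta}=\sigma_j(\alpha,\beta)
\qquad\text{for all }j\text{ and all }|\alpha|,|\beta|\le r\ .$$
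\end{lem}
\begin{proof}
For $(c,d)\in(\F_p^\times)^2$ choose integers $n_j(c,d)\ge0$ with
$$n_j(c,d)\equiv\sum_{\alpha,\beta}\sigma_j(\alpha,\beta)\,c^\alpha d^{-\beta}
\pmod p\ .$$
The sum $\sum_{c\in\F_p^\times}c^e$ equals $-1$ if $p-1$ divides $e$, and it
vanishes otherwise. Since $p-1>2r$, we obtain
$$\sum_{c,d}n_j(c,d)\,c^{-\alpha}d^\beta=\sigma_j(\alpha,\beta)
\qquad\text{for }|\alpha|,|\beta|\le r\ .$$
As $\sigma_j(0,0)=0$, the total $\sum_{c,d}n_j(c,d)$ is divisible by $p$. By
\ref{Delta} we can add multiples of $p$ to the $n_j(1,1)$ so that all totals
equal the same admissible number $h$.

Let the list $(c_{j,a},d_{j,a})_a$ contain the pair $(c,d)$ exactly $n_j(c,d)$
times. This is a corner datum, since $\sigma_j(-1,0)=\sigma_j(0,1)=0$.
\end{proof}

\subsubsection{}
For a sequence $m=(m_1,\dots,m_r)$ of non-negative integers with
$\sum_jm_j\le k$ we put
$$\alpha_i(m):=\sum_{j=i}^r(2m_j-1)\ ,\qquad\alpha_{r+1}(m):=0\ .$$
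These numbers determine $m$, and $-r\le\alpha_i(m)\le i$ for $1\le i\le r$.
Moreover $\alpha_1(m)=1$ if and only if $\sum_jm_j=k$. Let $P_m$ be the
coefficient of $x_1^{2m_1}\cdots x_r^{2m_r}$ in $P(1,x_1,\dots,x_r)$. If $m$ is
a partition $\mu$ of $k$ padded with zeros, then $P_m=P[\mu]$.

\begin{prop}\label{sum}
Let $g$ be the isometry which Proposition \ref{fixed} associates to the corner
datum of Lemma \ref{moments}. Then
$$\varphi_g(P)=\nu\sum_mP_m\prod_{j=1}^r
\sigma_j\big(\alpha_j(m),\alpha_{j+1}(m)\big)\ .$$
\end{prop}
\begin{proof}
By (\ref{phig}) and Proposition \ref{fixed} we have
$$\varphi_g(P)=\nu\sum_mP_m\sum_{\mathbf a}\prod_{j=1}^r
\theta_j(\mathbf a)^{2m_j-1}\ .$$
Formula (\ref{theta}) gives
$$\prod_{j=1}^r\theta_j(\mathbf a)^{2m_j-1}
=\prod_{j=1}^rc_{j,a_j}^{-\alpha_j(m)}\,d_{j,a_j}^{\,\alpha_{j+1}(m)}\ .$$
The sum over $\mathbf a$ is therefore a product of $r$ sums, and Lemma
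\ref{moments} evaluates each of them.
\end{proof}

\subsection{Proofs of the theorems}

\subsubsection{}
We write $\mathbf 1_{(\alpha,\beta)}$ for the characteristic function of a point
of $\Z^2$.

\begin{proof}[Proof of Theorem \ref{general}]
By Proposition \ref{reduce} it suffices to find functions $\sigma_j$ for which
$\varphi_g=\nu\varphi$. The unit $\nu\in\F_p^\times$ is then absorbed by
renumbering the $M_l$.

1. Since $k\le r$, we can write $\mu$ as a non-decreasing sequence $m$ of length
$r$, with zeros in front. As $i$ decreases from $r$ to $1$, the number
$\alpha_i(m)$ starts at a positive value and increases as long as $m_i\ge1$.
After that it decreases in steps of one, and it ends at $\alpha_1(m)=1$. Hence
$1\le\alpha_i(m)\le r$ for $1\le i\le r$, and we may take
$$\sigma_j:=\mathbf 1_{(\alpha_j(m),\,\alpha_{j+1}(m))}\ .$$
Only this $m$ contributes in Proposition \ref{sum}, so
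$\varphi_g(P)=\nu P[\mu]$.

2. Here $r\ge3$. We take $\sigma_j:=\mathbf 1_{(j,j+1)}$ for $j\le r-2$, and
$$\sigma_{r-1}:=\mathbf 1_{(r-1,r)}+\mathbf 1_{(r-1,r-2)}\ ,\qquad
\sigma_r:=x\,\mathbf 1_{(r,0)}+y\,\mathbf 1_{(r-2,0)}\ .$$
A sequence $m$ can contribute only if $\alpha_i(m)=i$ for $i<r$ and
$\alpha_r(m)\in\{r,r-2\}$. These sequences are $(0,\dots,0,k)$ and
$(0,\dots,0,1,k-1)$. Thus $\varphi_g(P)=\nu(xP[k]+yP[k-1,1])$.
\end{proof}

\subsubsection{}
\begin{proof}[Proof of Theorem \ref{main}]
We apply Theorem \ref{general} with $\varphi(P)=P[k]$. The number
$\varphi(L_k)$ is the coefficient of $x^{2k}$ in $x/\tanh x$, that is,
$$\varphi(L_k)=\frac{2^{2k}B_{2k}}{(2k)!}\ .$$
By assumption it is a unit modulo $p$. After renumbering we therefore have
$\eta(M_l)\equiv l/p$. For $l\ne0$ the invariant $\widehat{DL_k}(M_l)$ has order
$p$, and Lemma \ref{obstr} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
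Fix a prime $p>4^k$. Choose $(x,y)\in\F_p^2\setminus\{0\}$ with
$$xL_k[k]+yL_k[k-1,1]=0\ ,$$
and apply the second case of Theorem \ref{general}. Then $\eta(M_1)\in\Z$. The
functionals $P[\mu]$ form a basis, so $\varphi(P)\ne0$ for some $P\in\cP$. For
this $P$ the invariant $\hat P(M_1)$ has order $p$, and Lemma \ref{obstr}
applies again.
\end{proof}

\subsection{The case $k=2$: dimension seven}

\subsubsection{}
For $k=2$ the second case of Theorem \ref{general} covers every functional on
$\cP$. We have
$$\varphi(p_1^2)=x+2y\ ,\qquad\varphi(p_2)=y\ ,\qquad
\varphi(L_2)=\frac{5y-x}{45}\ .$$
Thus for every prime $p\ge17$, each element of $(\frac1p\Z/\Z)^2$ is the pair
$(\widehat{p_1^2}(M),\hat p_2(M))$ of a closed connected oriented hyperbolic
seven-manifold. The choice $(x,y)=(-45,0)$ gives $\eta\equiv1/p$. The choice
$(x,y)=(5,1)$ gives an integral eta invariant and $\hat p_2=1/p$. Both manifolds
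are boundaries of smooth oriented eight-manifolds, and neither bounds
geometrically.

\subsubsection{}
All our results concern oriented fillings in dimensions $4k-1$. We make no claim
about non-orientable fillings, or about the existence of hyperbolic manifolds
with irrational eta invariant.

\end{document}
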